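\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\makeatletter \@addtoreset{equation}{section} \makeatother

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\calA}{{\cal A}}
\newcommand{\calB}{{\cal B}}
\newcommand{\calD}{{\cal D}}
\newcommand{\calM}{{\cal M}}
\newcommand{\calP}{{\cal P}}
\newcommand{\calQ}{{\cal Q}}
\newcommand{\calZ}{{\cal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand\qed{\hfill\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{Convergent Normal Forms and Analytic Classification of Twist Hamiltonians}
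\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, up to analytic symplectic conjugacy, time-periodic Hamiltonian systems with one degree of freedom near an elliptic singular point or an invariant torus with nonzero twist. Neither integrability nor a Diophantine condition on the frequency is assumed. The Birkhoff series is replaced by a convergent normal form, which depends on one function of the action and on one number for each resonance. All small values of these moduli occur. The moduli are complete up to the action of an abelian group of shears, and for reversible systems this ambiguity disappears.
\end{abstract}

\section{Introduction}

Consider the system $\dot x = i\,\partial H/\partial y$, $\dot y = -i\,\partial H/\partial x$ with Hamiltonian
\begin{equation}
\label{germE}
  H = \omega_0 I + \frac b2 I^2 + H_*(x,y,t), \qquad
  I = xy, \quad H_* = O_5(x,y), \quad 2\omega_0\notin\mZ .
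\end{equation}
The function $H$ is analytic, $2\pi$-periodic in $t$, and real for $y=\bar x$, $t\in\mR$. The twist $b$ is positive.\footnote{The case $b<0$ is reduced to this one by reversing the time.}
An elliptic periodic orbit with nonzero twist takes this form if it has no resonances of order $\le 4$. Along with (\ref{germE}) we consider the real-analytic system $\dot q = \partial H/\partial I$, $\dot I = -\partial H/\partial q$, $q \bmod 2\pi$, near an invariant torus:
\begin{equation}
\label{germA}
  H = \omega_0 I + \frac b2 I^2 + H_*(q,I,t), \qquad
  H_* = O(I^3), \quad \omega_0\notin\mQ .
\end{equation}
Both forms also describe autonomous systems with two degrees of freedom on an energy level.

Two such germs are called conjugate if the solutions of one are taken to the solutions of the other by a real-analytic symplectic change of variables, $2\pi$-periodic in $t$, which preserves the origin (or preserves the torus $I=0$ and is homotopic to the identity). This amounts to conjugacy of the area-preserving period maps. For the inclusion of maps into flows see \cite{KP,PT}.

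If $H_*$ does not depend on $t$, the Birkhoff normal form \cite{Birk} of (\ref{germE}) converges and determines the conjugacy class. Treschev \cite{Tre} has computed it as an explicit functional of $H_*$, and has given formulas for the formal normal form in any dimension. As soon as $H_*$ depends on $t$, the situation changes. Typically the normalizing transformation diverges (Siegel \cite{Sie}), and so does the normal form itself (Krikorian \cite{Krik}, see also \cite{PM,Fay}). Hence the formal theory leaves two basic questions unanswered:
\begin{itemize}
\item to what normal form can a non-integrable system be reduced by a {\it convergent} transformation?
\item what are the invariants of analytic conjugacy, and what values do they take?
\end{itemize}
In this paper we answer these questions for the systems (\ref{germE}) and (\ref{germA}).

\section{Main results}

\subsection{Hamiltonians and transformations}

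First we work in a fixed domain. Germs are discussed in Section \ref{sec:germs0}. We treat two cases in parallel.
\smallskip

{\bf (A)} Annulus. The coordinates are $q,p$, and $e_{kl} = e^{i(kq+lt)}$.

{\bf (E)} Elliptic point. The coordinates are $x,y$. We put $p = p_0 + xy$, where $p_0\in[-\frac1{10},\frac1{10}]$, and $e_{kl} = x^k e^{ilt}$ for $k\ge0$, $e_{kl} = y^{-k} e^{ilt}$ for $k<0$.
\smallskip

In both cases functions are expanded as $f = \sum_{k,l\in\mZ} f_{kl}(p) e_{kl}$, and $\langle f\rangle = f_{00}$. Reality of $f$ means $f_{-k,-l}(p) = \overline{f_{kl}(\bar p)}$. The Hamiltonians have the form
\begin{equation}
\label{H}
  H = \omega p + \kappa\big( h(p) + F \big), \qquad
  h = \frac{p^2}2 + c\Big(p - \frac{p^3}3\Big), \quad
  F = O\big((1-p^2)^2\big).
\end{equation}
Here $\omega\in\mR$ and $0<\kappa\le1$ are arbitrary, while the number $c$ and the perturbation $F$ are small. Thus $p=\pm1$ are invariant tori with frequencies $\omega\pm\kappa$. In case (E) one of them is complex.

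We put $p = \tanh(z/2)$ and define the lens $D_a$ and the pair of crescents $A_{aa'}$:
$$
  D_a = \{ |\im z| < a \}, \qquad
  A_{aa'} = \{ a < |\im z| < a' \}, \qquad
  \pi/4 \le a < a' \le 3\pi/4 .
$$
A lens is a neighborhood of the interval $-1<p<1$, bounded by two circular arcs with ends at $\pm1$. Let
$$
  d = |1-p^2|, \qquad
  \lambda_{kl}(p) = \frac{l+k\omega}\kappa + kp, \qquad
  m_{kl}(p) = 1 + |k| + \frac{|\lambda_{kl}|}d .
$$
For an open set $U\subset D_{3\pi/4}$ let $Y^\sigma(U)$ and $X^\sigma(U)$ be the spaces of series $f$ with coefficients holomorphic in $U$ and with finite norms
$$
  \sum_{k,l} e^{\rho|k|+\tau|l|} \sup_U \frac{|f_{kl}|}{d^\sigma}
  \qquad\mbox{and}\qquad
  \sum_{k,l} e^{\rho|k|+\tau|l|} \sup_U \frac{m_{kl}|f_{kl}|}{d^\sigma}
$$
respectively. The number $\tau>0$ is fixed. We take $\rho>0$ in case (A) and $\rho>10$ in case (E). Perturbations $F$ are taken from $Y^2(D_a)$. Define the operator
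$$
  \calD f = \sum i\lambda_{kl} f_{kl}\, e_{kl}.
$$
In case (A) it equals $\kappa^{-1}(\partial_t+\omega\partial_q) + p\,\partial_q$, and $G\in X^1$ means that $G,G_q\in Y^1$ and $\calD G\in Y^2$.

In case (A) a {\it small transformation} is the map $\Phi_G : (Q,P)\mapsto(q,p)$,
\begin{equation}
\label{gen}
  q = Q + G_p(Q,p,t), \qquad P = p + G_Q(Q,p,t),
\end{equation}
where $G\in X^1(D_a)$ is small. In case (E) we use two charts of type (A): the $x$-chart $\frac1{10}<|x|<e^\rho$ with $x=e^{iq}$, and the $y$-chart $\frac1{10}<|y|<e^\rho$ with $y=e^{-iq}$. A small transformation is then a symplectic map, holomorphic in $x,y,t$ also near $x=y=0$, which has the form (\ref{gen}) in both charts. Small transformations preserve the form (\ref{H}) and the numbers $\omega,\kappa,c$.
\smallskip

{\bf Convention}. The pair $s = (a,\rho)$ is called a size. A map is {\it defined for small data} if for any sizes $s'<s$ it is holomorphic and bounded on the ball of some radius $\eps$ in the norm of size $s$, for $|c|<\eps$, with values in the space of size $s'$. The radius and the bound depend only on $s$ and $s'$. In particular, they do not depend on $\omega$ and $\kappa$. Uniqueness always refers to objects whose norm is less than a constant depending only on their size. By $O_2$ we denote terms of at least second order in the small data and $c$.

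\subsection{The normal form}

The harmonic $e_{kl}$ is resonant if $\lambda_{kl}$ vanishes at a point of the interval $(-1,1)$. We denote the set of such indices and the resonant points by
$$
  \calZ = \{ (k,l) : |l+k\omega| < \kappa|k| \}, \qquad
  p_{kl} = -\frac{l+k\omega}{\kappa k}.
$$

\begin{dfn}
The space of moduli $\calM\subset Y^2(D_a)$ consists of the functions
$$
  M = n(p) + (1-p^2)^2\, V, \qquad
  V = \sum_{(k,l)\in\calZ} V_{kl}\, e_{kl}, \quad V_{kl}\in\mC .
$$
The projection $\calA : Y^2(D_a)\to\calM$ is given by $n = \langle F\rangle$, $V_{kl} = F_{kl}(p_{kl})/(1-p_{kl}^2)^2$.
\end{dfn}

The numbers $F_{kl}(p_{kl})$ are the first-order obstructions to integrability found by Poincar\'e \cite{Poi}. We show that they can be corrected, by convergent series in $F$, to a complete system of invariants.

Below $g = g(p)$ is a small function from $Y^1(D_a)$. It generates the shear $q\mapsto q+g'(p)$.

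\begin{theo}
\label{theo:NF}
In both cases (A) and (E) there exist maps
$$
  \calM\ni M\mapsto F_M\in Y^2, \qquad
  (F,g)\mapsto M(F,g)\in\calM, \qquad
  (F,g)\mapsto \Phi(F,g),
$$
defined for small data and real for real data, with the following properties.

(1) $\Phi(F,g)$ is a small transformation which reduces $F$ to the normal form $F_{M(F,g)}$.

(2) If a small transformation $\Phi$ reduces $F$ to some $F_M$, then $\Phi = \Phi(F,g)$ and $M = M(F,g)$ for a unique $g$.

(3) $M(F_M,0) = M$. Hence every small modulus is realized.

(4) $F_M = M + O_2$, and $F_M = M$ if $V=0$. Moreover,
\begin{equation}
\label{first}
  M(F,g) = \calA\Big( \sum e^{ikg'(p)} F_{kl}(p)\, e_{kl} \Big)
         + O\big( (|c|+\|F\|)\,\|F\| \big).
\end{equation}
\end{theo}

\subsection{Classification}

We put $M(F) = M(F,0)$ and $g\cdot M = M(F_M,g)$. A Hamiltonian is called reversible if it is invariant under $(q,t)\mapsto(-q,-t)$, or under $(x,y,t)\mapsto(y,x,-t)$ in case (E).

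\begin{theo}
\label{theo:class}
Let $F$ and $F'$ be small.

(1) The map $(g,M)\mapsto g\cdot M$ is a local action of the additive group of functions $g$. It preserves the component $n$. To first order it multiplies $V_{kl}$ by $e^{ikg'(p_{kl})}$.

(2) $F$ and $F'$ are conjugate by a small transformation iff $M(F') = g\cdot M(F)$ for some small $g$.

(3) $F$ is conjugate by a small transformation to a function of $p$ iff the component $V$ of $M(F)$ vanishes.

(4) Reversible $F$ and $F'$ are conjugate by a small transformation commuting with the reversing involution iff $M(F') = M(F)$.
\end{theo}

\subsection{Germs}
\label{sec:germs0}

Fix a small absolute constant $\gamma>0$. A {\it scale} at $\omega_0$ is a pair of frequencies $\omega_\pm = \omega\pm\kappa$, $0<\kappa\le1$, such that
$$
  |\omega-\omega_0|\le\kappa/20, \qquad
  |l+k\omega_\pm| \ge \gamma\kappa k^{-2} \quad\mbox{for all } k\ne0,\; l\in\mZ .
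$$
Every $\omega_0$ has scales with arbitrarily small $\kappa$. For small $\kappa$ the germ (\ref{germE}) or (\ref{germA}) has invariant tori with the frequencies $\omega_\pm$. Let $I_-<0<I_+$ be their actions. In Section \ref{sec:germs} we straighten these tori and obtain a Hamiltonian (\ref{H}) with $|c|+\|F\|\to0$ as $\kappa\to0$. The {\it modulus of the germ} at this scale is $(I_-,I_+,c,M(F))$. A rotation through the angle $\vartheta$ acts on it by $V_{kl}\mapsto e^{ik\vartheta}V_{kl}$.

\begin{theo}
\label{theo:germ}
For two germs of the form (\ref{germE}), or two germs of the form (\ref{germA}), with the same $\omega_0$ and $b$ the following conditions are equivalent.

(i) The germs are analytically conjugate.

(ii) At every sufficiently small scale their moduli coincide up to a rotation and the action of a small real $g$.

(iii) This holds at one sufficiently small scale.
\end{theo}

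In (i) the conjugacy is not assumed to be close to the identity. In (\ref{germE}) the frequency $\omega_0$ may be Liouville or even rational.

\begin{cor}
A germ (\ref{germE}) or (\ref{germA}) is analytically conjugate to a function of $I$ iff $V=0$ at one, and then at every, sufficiently small scale.
\end{cor}

This follows from Theorem \ref{theo:germ} and Theorem \ref{theo:class}(3).
\smallskip

Let us indicate the limits of these results. The normal form $F_M$ is given by a convergent iteration, not by a finite formula. The moduli are free parameters in a fixed domain, whereas a germ has a modulus at each small scale. We prove nothing for three or more degrees of freedom. Our method needs open sets of complex frequencies which are free of resonances, and in higher dimension there are no such sets.

The form of the results (invariance, completeness, realization) follows the classifications of resonant germs by Ecalle \cite{Eca}, Voronin \cite{Vor}, and Martinet and Ramis \cite{MR}. In those problems there are no small divisors. We do not know of an earlier classification of this kind for non-integrable twist systems, where the resonances are dense. The refinements of the Birkhoff form by Gelfreich and Gelfreikh \cite{GG} and by Garay and van Straten \cite{GS} are formal. The latter keeps the poles at the resonances.

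Several ideas in the proof have a history. Invariant curves with non-real frequencies, on domains pinched at real points, are studied in \cite{CMS,Krik,FKT}. De la Llave and Saprykina \cite{LS} divide by action-dependent divisors to prove convergence of the normalization when the Birkhoff form is quadratic. Loray \cite{Lor} obtains convergent normal forms of foliations by gluing a disc to an exterior model. Factorization of a symplectic map into an interior and an exterior part is the Riemann--Hilbert problem of dispersionless hierarchies \cite{TT}.

The plan is as follows. Over the crescents there are no resonances, and every system (\ref{H}) is integrable there. We split the integrating transformation into two factors. One is holomorphic in the whole lens and is the normalizing transformation. The other carries the invariants.

\section{Linear operators}
\label{sec:lin}

Below $C$ denotes constants which depend only on the sizes involved. The letter $Z$ stands for either $X$ or $Y$.

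\begin{lem}
\label{lem:weight}
(a) $m_{k+k',l+l'}\le m_{kl}\,m_{k'l'}$.

(b) Let $W = d^{-\sigma}$ or $W = m_{kl}d^{-\sigma}$, $0\le\sigma\le2$. Then $W(z)\le Ce^{C|\re(z-\zeta)|}W(\zeta)$ for all $z,\zeta\in D_{3\pi/4}$.

(c) On $A_{\pi/4,3\pi/4}$ we have $d\,m_{kl}\le C|\lambda_{kl}|$ for $(k,l)\ne0$.
\end{lem}

{\it Proof}. Assertion (a) holds because $\lambda_{kl}$ is linear in $(k,l)$. We have
$$
  d = |\cosh(z/2)|^{-2}, \quad
  |p(z)-p(\zeta)| = \Big|\sinh\frac{z-\zeta}2\Big| \sqrt{d(z)d(\zeta)}, \quad
  \im p = \frac d2\sin\im z .
$$
So $d$ is comparable with $e^{-|\re z|}$, and the second identity gives (b). The third one gives $|\lambda_{kl}|\ge|k|d/3$ on the crescents. For $k=0$ we use $|\lambda_{0l}|\ge1$ and $d\le7$. \qed

By (a) multiplication $Z^\sigma\times Z^{\sigma'}\to Z^{\sigma+\sigma'}$ is bounded. By (b) and the Cauchy estimates in discs of radius proportional to $d$, the operator $\partial_p^j : Z^\sigma\to Z^{\sigma-j}$ has norm at most $C^{j+1}j!$ if the lens or the crescents are slightly reduced. The same bound holds for $\partial_q^j : Z^\sigma\to Z^\sigma$ if the strip of analyticity in $q$ is reduced. The Taylor formula now gives the following.

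\begin{cor}
\label{cor:subst}
In case (A) the substitution $(f,v,u)\mapsto f(q+v,p+u,t)$ is a bounded holomorphic map $Z^\sigma\times Z^0\times Z^1\to Z^\sigma$ for small $v,u$. The domain of $f$ in $p$ has to be larger than that of the result only if $u\ne0$, and the domain in $q$ only if $v\ne0$. The functions $u,v$ are needed only on the domain of the result.
\end{cor}

In particular, by the implicit function theorem, the shifts $p\mapsto p+u$ and $q\mapsto q+v$ have inverses of the same form on slightly smaller domains.

For $f\in Z^\sigma(A_{aa'})$ and $a<\beta<a'$ consider, harmonic by harmonic, the integral
$$
  \frac1{2\pi i}\int_{\partial D_\beta} f(\zeta)\,\frac{e^{-(\zeta-z)^2}}{\zeta-z}\,d\zeta .
$$
Its contour consists of the two lines $\im\zeta=\pm\beta$. We denote the integral by $\Pi_+f$ if $|\im z|<\beta$, and by $-\Pi_-f$ if $|\im z|>\beta$.

\begin{lem}
\label{lem:Pi}
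The operators $\Pi_+ : Z^\sigma(A_{aa'})\to Z^\sigma(D_{a'})$ and $\Pi_- : Z^\sigma(A_{aa'})\to Z^\sigma(A_{a,3\pi/4})$ are bounded and do not depend on $\beta$. Their sum is the identity, and $\Pi_+f=f$ for $f\in Z^\sigma(D_{a'})$.
\end{lem}

{\it Proof}. The identities follow from the Cauchy formula. By Lemma \ref{lem:weight}(b) the Gaussian factor absorbs the ratio of the weights. This bounds the integral when $z$ stays at a fixed distance from the contour. Taking $\beta$ near $a'$, we bound $\Pi_+f$ for $|\im z|\le(a+a')/2$. Taking $\beta$ near $a$, we bound $\Pi_-f$ for $|\im z|\ge(a+a')/2$. The remaining bounds follow from $f = \Pi_+f+\Pi_-f$. \qed

We put
$$
  \calB f = \sum_{(k,l)\ne0}\frac{f_{kl}}{i\lambda_{kl}}\,e_{kl}, \qquad
  \calQ f = \Pi_+\langle f\rangle + \calB(\id-\calA)\Pi_+\calD f .
$$

\begin{lem}
\label{lem:Q}
The operators $\calB : Y^2(A_{aa'})\to X^1(A_{aa'})$,
$$
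  \calQ : X^1(A_{aa'})\to X^1(D_{a'}), \qquad
  \id-\calQ : X^1(A_{aa'})\to X^1(A_{a,3\pi/4})
$$
are bounded, and $\calQ f=f$ for $f\in X^1(D_{a'})$. For a function $g=g(p)$
\begin{equation}
\label{Qiff}
  \calQ f = g \quad\Longleftrightarrow\quad
  \Pi_+\calD f\in\calM \;\mbox{ and }\; \Pi_+\langle f\rangle = g .
\end{equation}
\end{lem}

{\it Proof}. The bound for $\calB$ is Lemma \ref{lem:weight}(c). The projection $\calA$ is bounded by the definition of the norm in $Y^2$.

Let $f\in Y^2(D_{a'})$. For $(k,l)\ne0$ the divisor $\lambda_{kl}$ has a zero in the lens only if $(k,l)\in\calZ$. In that case the corresponding harmonic of $f-\calA f$ vanishes at $p_{kl}$. Hence each harmonic of $\calB(\id-\calA)f$ is holomorphic in the lens and has at most exponential growth in $z$. So it is reproduced by $\Pi_+$ from its values on the crescents, and Lemma \ref{lem:Pi} gives the bound in $X^1(D_{a'})$. This proves that $\calQ$ is bounded.

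Next,
$$
  (\id-\calQ)f = \Pi_-\langle f\rangle + \calB(\Pi_- + \calA\Pi_+)\calD f .
$$
Here $\calA\Pi_+\calD f$ has the form $(1-p^2)^2V$ and is defined for all $p$. This gives the last bound. Finally, $\calA\calD=0$ on $X^1(D_{a'})$, so $\calQ$ is the identity on this space. Assertion (\ref{Qiff}) is immediate from the definition of $\calQ$. \qed

\section{A gluing lemma}

A {\it chain} is a family of Banach spaces $E_{ij}$, $0\le i<j\le6$, with the following structure. There are bounded injective restriction maps $E_{ij}\to E_{i'j'}$ for $i\le i'<j'\le j$. There are complementary projections $\calP_\pm$ which commute with the restrictions and act boundedly as follows:
$$
  \calP_+ : E_{ij}\to E_{0j}, \qquad \calP_- : E_{ij}\to E_{i6}.
$$
For $\pi/4<a_0<\ldots<a_6$ Section \ref{sec:lin} gives two examples:
\begin{equation}
\label{chains}
  E_{ij} = Y^2(A_{a_ia_j}),\;\; \calP_+=\Pi_+ ; \qquad\qquad
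  E_{ij} = X^1(A_{a_ia_j}),\;\; \calP_+=\calQ .
\end{equation}
In both of them $\calP_-f=0$ means that $f$ extends to the lens.

\begin{dfn}
Let $T(f)=T(f,\mu)$ depend on a parameter $\mu$ from a Banach space. We call $T$ near-identity if

(a) for $j-i\ge3$ it maps a ball of pairs $(f,\mu)$, $f\in E_{ij}$, holomorphically and boundedly to $E_{i+1,j-1}$, and commutes with the restrictions;

(b) it vanishes at $(0,0)$, and its derivative in $f$ at this point is the restriction;

(c) it has an inverse $T'$ with the properties (a) and (b).
\end{dfn}

Such a map loses a part of the domain, so the inverse function theorem cannot be applied to $\calP_+T$ directly. We recover the loss by using $T$ on one side of the chain and $T'$ on the other.

\begin{lem}
\label{lem:glue}
Let $T$ be near-identity. For small $\mu$ and $\phi_\pm\in\calP_\pm E_{06}$ the system
\begin{equation}
\label{glue}
  \calP_-f = \phi_-, \qquad \calP_+Tf = \phi_+
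\end{equation}
has a unique small solution $f\in E_{05}$. Moreover $Tf\in E_{16}$, and both $f$ and $Tf$ are holomorphic in $(\phi_\pm,\mu)$.
\end{lem}

{\it Proof}. Any solution of (\ref{glue}) satisfies
\begin{equation}
\label{fix}
  f = \phi_- + \calP_+T'\psi, \qquad \psi = \phi_+ + \calP_-Tf .
\end{equation}
The operators in (\ref{fix}) act as follows:
$$
  E_{05}\stackrel{T}\longrightarrow E_{14}\stackrel{\calP_-}\longrightarrow E_{16}
  \stackrel{T'}\longrightarrow E_{25}\stackrel{\calP_+}\longrightarrow E_{05}.
$$
The derivative of this composition at the origin is $\calP_+\calP_-=0$. By the implicit function theorem (\ref{fix}) has a unique small solution, which is holomorphic in the data.

It remains to show that $Tf=\psi$. Put
$$
  \Delta = Tf-\psi = \calP_+Tf-\phi_+\in E_{04}, \qquad
  \Delta' = T'\psi-f = \calP_-T'\psi-\phi_-\in E_{26}.
$$
Near the origin $T-\id$ and $T'-\id$ have an arbitrarily small Lipschitz constant $\delta$. Therefore
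\begin{eqnarray*}
  \Delta' = T'\psi-T'Tf &=& -\Delta + O(\delta\|\Delta\|_{04}) \quad\mbox{in } E_{23}, \\
  \Delta = Tf-TT'\psi &=& -\Delta' + O(\delta\|\Delta'\|_{26}) \quad\mbox{in } E_{34}.
\end{eqnarray*}
Apply $\calP_-$ to the first equation and $\calP_+$ to the second. Since $\calP_-\Delta=\calP_+\Delta'=0$, we obtain $\|\Delta'\|_{26}\le C\delta\|\Delta\|_{04}$ and $\|\Delta\|_{04}\le C\delta\|\Delta'\|_{26}$. Hence $\Delta=0$. \qed

\section{Generating functions}

Let $F^G$ denote the perturbation obtained from $F$ by the transformation with generating function $G$. In case (E) the meaning of $G$ is explained in Section \ref{sec:E}. We use this notation over a lens and over crescents. The following proposition contains everything we need from the nonlinear theory.

\begin{prop}
\label{prop:main}
In both cases (A) and (E) the following holds for small data.

(a) The map $Y^2\times X^1\ni(F,G)\mapsto F^G\in Y^2$ is holomorphic, and $F^G=F-\calD G+O_2$. If $g=g(p)$, then $F^g=\sum e^{ikg'}F_{kl}e_{kl}$.

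(b) The composition $\Phi_S\circ\Phi_G$ has a generating function $G\star S\in X^1$, and $(F^S)^G=F^{G\star S}$. If $g=g(p)$, then $G\star(S+g)=G\star S+g$. The map $G\mapsto G\star S$ is near-identity on the second chain (\ref{chains}). Its parameter $S$ is taken from a space with a larger $\rho$.

(c) There is a near-identity map $T$ on the first chain (\ref{chains}), with parameter $c$, such that for $\nu=\nu(p)\in Y^2$ and $S\in X^1$
$$
  F=\nu^S \quad\Longleftrightarrow\quad TF=\nu-\calD S .
$$
\end{prop}

By (b) the inverse of a small transformation is small: it is enough to solve $G\star S=0$. Note also that a generating function from $X^1$ is determined by its transformation. Indeed, the additive function of $t$ is fixed by the decay as $p\to\pm1$. In particular, $\star$ is associative.
\medskip

{\it Proof of Proposition \ref{prop:main} in case (A)}. (a) The old Hamiltonian at $(q,p)$ equals the new one at $(Q,P)$ plus $G_t$. For the Hamiltonians (\ref{H}) this means
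\begin{equation}
\label{conj}
  F^G(Q,p+G_Q,t) = F(Q+G_p,p,t) - \calD G - R(G_Q),
\end{equation}
where
$$
  R(u) = h(p+u)-h(p)-pu = c(1-p^2)u + \Big(\frac12-cp\Big)u^2 - \frac c3u^3 .
$$
We have $G_Q\in Y^1$, $G_p\in Y^0$, $\calD G\in Y^2$, and $R$ maps $Y^1$ to $Y^2$. Now (a) follows from Corollary \ref{cor:subst}.

(b) We put
$$
  G\star S = G(Q,p+u,t) + S(Q+v,p,t) - uv,
$$
where $(u,v)$ is the critical point of the right-hand side:
$$
  v = G_p(Q,p+u,t), \qquad u = S_q(Q+v,p,t).
$$
By Corollary \ref{cor:subst} and the implicit function theorem these equations have a unique small solution $(u,v)\in X^1\times X^0$. The function $G$ is not shifted in $Q$. Hence its strip in $Q$ is not reduced, provided $S$ is given in a wider strip. Differentiating the critical value, we see that $G\star S$ generates $\Phi_S\circ\Phi_G$ and $(G\star S)_t=G_t+S_t$. Clearly $G\star S=G+S+O_2$. Adding a function of $p$ to $S$ does not change $u$ and $v$.

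The inverse map recovers $G$ from $K=G\star S$ in the same way:
$$
  G = K(Q,p-u,t) - S(Q+v,p-u,t) + uv,
$$
where $u=S_q(Q+v,p-u,t)$ and $v=K_p(Q,p-u,t)-S_p(Q+v,p-u,t)$. Again $K$ is not shifted in $Q$.

(c) By (\ref{conj}) the equation $F=\nu^S$ is the Hamilton--Jacobi equation
$$
  \calD S + R(S_q) + F(q,p+S_q,t) = \nu(p).
$$
Put $\Xi=\nu-\calD S$. Then $\nu=\langle\Xi\rangle$ and $S-\langle S\rangle=-\calB\Xi$, so the equation takes the form
\begin{equation}
\label{HJ}
  \Xi = R(u) + F(q,p+u,t), \qquad u = -\partial_q\calB\Xi .
\end{equation}
Over the crescents the operator $\partial_q\calB : Y^2\to Y^1$ is bounded without any loss of domain. Let $F$ be given on slightly wider crescents. By Corollary \ref{cor:subst} and the implicit function theorem (\ref{HJ}) has a unique small solution $\Xi=:TF=F+O_2$. Conversely, given $\Xi$, we find $F$ from (\ref{HJ}) by inverting the shift $p\mapsto p+u$. Neither operation changes $\rho$. \qed

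This proof applies without changes to any strip $\rho_1<\im q<\rho_2$. We use this remark in Section \ref{sec:E}.

\section{Proof of Theorems \ref{theo:NF} and \ref{theo:class}}

The arguments in this section use only Proposition \ref{prop:main}. Hence they cover both cases. The operators $\Pi_\pm$ and $\calQ$ do not depend on the contours. By the uniqueness in Lemma \ref{lem:glue} the objects constructed below do not depend on the choice of the chain and of the sizes.

\subsection{Proof of Theorem \ref{theo:NF}}

{\bf Normal forms}. Let $M\in\calM$. Apply Lemma \ref{lem:glue} to the first chain (\ref{chains}), the map $T$, and $\phi_-=0$, $\phi_+=M$. We obtain a unique small function $F_M$, holomorphic in the lens, such that
\begin{equation}
\label{FM}
  \Pi_+TF_M = M .
\end{equation}
We have $F_M=M+O_2$. If $M=n(p)$, then $TM=M$ and so $F_M=M$.
\smallskip

{\bf Normalization}. Given $F$, put $\nu=\langle TF\rangle$ and $\Sigma=-\calB TF$. Then $F=\nu^\Sigma$ over the crescents and $\langle\Sigma\rangle=0$. For a small $G$, holomorphic in the lens, put $S=G\star\Sigma$. We call
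$$
  \Pi_+\langle S\rangle
$$
the {\it phase} of $G$ with respect to $F$. Since $F^G=\nu^S$, we have
\begin{equation}
\label{key}
  \Pi_+TF^G = \Pi_+\nu - \Pi_+\calD S .
\end{equation}
By the uniqueness in (\ref{FM}), $F^G$ is a normal form iff the left-hand side of (\ref{key}) lies in $\calM$. The function $\Pi_+\nu$ always lies in $\calM$. Therefore (\ref{Qiff}) shows that
\begin{equation}
\label{iff}
  \mbox{$F^G$ is a normal form and $G$ has phase $g$}
  \quad\Longleftrightarrow\quad \calQ(G\star\Sigma)=g .
\end{equation}

Apply Lemma \ref{lem:glue} to the second chain (\ref{chains}), the map $G\mapsto G\star\Sigma$, and $\phi_-=0$, $\phi_+=g$. It shows that the last equation has a unique small solution $G$, holomorphic in the lens. We put $\Phi(F,g)=\Phi_G$ and define $M(F,g)$ to be the function (\ref{key}). This proves (1) and (2). Assertion (3) holds because $G=0$ has zero phase.

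If $F=0$, then $\Sigma=0$, $G=g$, and $M=0$. Put $c=0$ and linearize the equation $F^G=F_M$ with respect to $F$ at this solution. By (\ref{conj}) we obtain $M=F^g-\calD G_1$, where $G_1$ is holomorphic in the lens.\footnote{In case (E) we use (\ref{conj}) in both charts.}
Since $\calA M=M$ and $\calA\calD=0$, this gives $M=\calA F^g$ to first order, which is (\ref{first}).

All the equations and operators above commute with complex conjugation. By uniqueness, real data give real solutions. \qed

\subsection{Proof of Theorem \ref{theo:class}}

Let $F'=F^G$, where $G$ is small and has phase $g$ with respect to $F$. We claim that
\begin{equation}
\label{law}
  M(F',g_1) = M(F,g_1+g).
\end{equation}
Indeed, let $\Sigma'$ be the function $\Sigma$ constructed for $F'$. By Proposition \ref{prop:main}(c) we have $G\star\Sigma=\Sigma'+\tilde g(p)$, where $\Pi_+\tilde g=g$. Let $G_1$ normalize $F'$ with phase $g_1$. Then $G_1\star G$ reduces $F$ to the same normal form, and
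$$
  (G_1\star G)\star\Sigma = G_1\star\Sigma' + \tilde g .
$$
Hence the phase of $G_1\star G$ equals $g_1+g$. This proves (\ref{law}).

(1) Taking $F'=F_{M(F,g)}$ in (\ref{law}), we obtain $g_1\cdot M(F,g)=M(F,g_1+g)$. For $F=F_M$ this is the group law. By (\ref{key}) the component $n$ equals $\Pi_+\nu$ and does not depend on $g$. The first-order formula follows from (\ref{first}).

(2) If $F'=F^G$, then by (\ref{law}) $M(F')=M(F,g)=g\cdot M(F)$. Conversely, this equation means that $F$ and $F'$ have a common normal form.

(3) If $V=0$, then the normal form is $n(p)$. Conversely, a function $n(p)$ satisfies $n^g=n$, so $g\cdot n=n$ for all $g$. It remains to use (2).

(4) The reversing involution acts on perturbations by $F_{kl}\mapsto F_{-k,-l}$ and on generating functions by $G_{kl}\mapsto-G_{-k,-l}$. All our constructions commute with it. So for reversible $F$ the functions $\Sigma$ and $G(F,0)$ are invariant. An invariant generating function has zero mean. Hence an invariant $G$ has zero phase, and (\ref{law}) gives $M(F^G)=M(F)$. Conversely, if the moduli are equal, then $F$ and $F'$ are reduced to the same normal form by invariant transformations. \qed

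\section{The elliptic point}
\label{sec:E}

In this section we prove Proposition \ref{prop:main} in case (E). Put $J=p-p_0$. Then $|J|<3$ in every lens and $|J|>0.3$ on the crescents. The disc $|J|\le0.31$ lies in $D_{\pi/4}$.

\subsection{Two charts}

We use the charts $r<|x|<e^\rho$ and $r<|y|<e^\rho$, where $\frac1{20}\le r\le\frac1{10}$. The spaces $X^\sigma$, $Y^\sigma$ in the $x$-chart are defined with the weight $\max(r^k,e^{\rho k})$ in place of $e^{\rho|k|}$, and similarly in the $y$-chart.

A function $f$ has restrictions $f^x$, $f^y$ to the charts. They are obtained by the substitutions $y=J/x$ and $x=J/y$, which are bounded operators because $3/r<e^\rho$. Conversely, given any pair $(f^x,f^y)$, we define the function $\Gamma(f^x,f^y)$ as follows. Its coefficients with $k>0$ are those of $f^x$. Its coefficients with $k<0$ are those of $f^y$. For $k=0$ we take the half-sum of the two. If $f^x$ and $f^y$ agree where the charts overlap, then they are the restrictions of $\Gamma(f^x,f^y)$.

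Generating functions change from one chart to the other in a nonlinear way. The angles in the two charts differ by $i\log(xy)$. Let $G^x$ be a generating function in the $x$-chart, $u=G^x_Q$, and $|J|>0.3$. Define $G^y$ by
\begin{equation}
\label{L}
  G^y\big(Q+i\log(J+u),\,p,t\big) = G^x(Q,p,t) + i\big(u-J\log(1+u/J)\big).
\end{equation}
Differentiating in $Q$, $p$, and $t$, we obtain at the corresponding points
$$
  G^y_Q=u, \qquad G^y_p=G^x_p-i\log(1+u/J), \qquad G^y_t=G^x_t .
$$
Hence $G^x$ and $G^y$ generate the same map and transform Hamiltonians in the same way. We call such a pair {\it compatible}. Any two functions from $X^1$ which generate the same map are compatible.

\begin{lem}
\label{lem:lift}
Let $U$ be a lens or a pair of crescents. For small $G\in X^1(U)$ there is a unique small compatible pair $\Lambda G=(G^x,G^y)$ such that $\Gamma\Lambda G=G$. The map $\Lambda$ is holomorphic, reduces neither $U$ nor $\rho$, and equals the pair of restrictions up to $O_2$. If $U$ is a lens, then $\Lambda G$ generates a small transformation, holomorphic near $x=y=0$.
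\end{lem}

{\it Proof}. {\bf Step 1}. First we remove the disc $|J|\le0.3$ from $U$. Let $LG^x$ be the function $G^y$ from (\ref{L}) after the substitution $y=J/x$. Then
$$
  (LG^x)\big(Q+i\log(1+u/J)\big) = G^x(Q) + i\big(u-J\log(1+u/J)\big).
$$
The inverse map is given by the same equation with $u=(LG^x)_Q$. Neither map involves a shift in $p$. By Corollary \ref{cor:subst}, $L$ is near-identity on the following chain: $E_{ij}$ is the space $X^1(U)$ on the annulus $10^{3-j}<|x|<10^{3-i}$, and $\calP_+$ keeps the negative powers of $x$.

Apply Lemma \ref{lem:glue} with
$$
  \phi_- = \sum_{k>0,\,l}G_{kl}\,x^ke^{ilt}, \qquad
  \phi_+ = \sum_{k<0,\,l}G_{kl}\,J^{-k}x^ke^{ilt}.
$$
These functions belong to $E_{06}$ since $e^\rho>3\cdot10^3$. We obtain $G^x$ for $10^{-2}<|x|<10^3$ and $LG^x$ for $10^{-3}<|x|<10^2$. The positive powers of $x$ in $G^x$ and the positive powers of $y$ in $G^y$ are prescribed by $G$, and they converge up to the radius $e^\rho$. The remaining powers are bounded for $|x|>r$ and $|y|>r$ respectively, because $r>10^{-2}$ and $3/r<10^2$. So $G^x$ and $G^y$ are defined in the whole charts.

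Adding the same function of $p,t$ to $G^x$ and $G^y$ preserves compatibility. We choose this function so that the terms with $k=0$ satisfy $\Gamma(G^x,G^y)=G$. Uniqueness follows from Lemma \ref{lem:glue} for a chain of annuli inside $\frac15<|x|<2$.
\smallskip

{\bf Step 2}. Let $U$ be a lens. We show that $\Lambda G$ extends to $|J|\le0.3$. Consider a formal series $\chi=\eps\chi_1+\eps^2\chi_2+\ldots$ whose coefficients are holomorphic in $x,y,t$ for $|x|,|y|<e^\rho$, $p\in U$. For fixed $t$ take the formal time-one map of the Hamiltonian $\chi$. In each chart it has a formal generating function. The coefficient of $\eps^j$ in this function is $\chi_j$ plus a differential polynomial in $\chi_1,\ldots,\chi_{j-1}$. So it is holomorphic for all $p\in U$. The two generating functions become compatible after adding a function of $t$ to one of them. We can choose $\chi_1,\chi_2,\ldots$ successively so that $\Gamma$ of this pair equals $\eps G$.

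A formal compatible pair is determined by its image under $\Gamma$, because this is true for the linearized equations. Hence our pair is the Taylor series of $\Lambda(\eps G)$ in $\eps$. Consequently the Laurent series in $J$ of any harmonic of $\Lambda(\eps G)$ on the circle $|J|=0.31$ has no negative powers. Thus the harmonics extend to the disc. The bounds follow from the maximum principle and Lemma \ref{lem:weight}(b).
\smallskip

{\bf Step 3}. The functions $G^x$ and $G^y$ now define holomorphic maps in the two charts over a slightly smaller lens. These maps agree over the crescents. The overlap of the charts is connected, so they agree on all of it. The charts cover the domain except for the bidisc $|x|,|y|\le r$. By the Hartogs theorem the map extends to this bidisc. The extension is symplectic by the identity theorem and close to the identity by the maximum principle. \qed

Thus in case (E) small transformations correspond one-to-one to small functions $G\in X^1(D_a)$. We write $\Phi_G$ for the map generated by $\Lambda G$. For $g=g(p)$ we have $\Lambda(G+g)=\Lambda G+(g,g)$.

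\subsection{Proof of Proposition \ref{prop:main} in case (E)}

Let $F^x,F^y$ be the restrictions of $F$, and let $(G^x,G^y)=\Lambda G$, $(S^x,S^y)=\Lambda S$.

(a) By case (A) we have the functions $(F^x)^{G^x}$ and $(F^y)^{G^y}$. They agree on the overlap because $G^x$ and $G^y$ are compatible. Hence they are the restrictions of one function $F^G$, which is their image under $\Gamma$. The required properties follow from case (A).

(b) We put $G\star S=\Gamma(G^x\star S^x,\,G^y\star S^y)$. Here we lift $G$ with $r=\frac1{10}$, and we lift $S$ with $r=\frac1{20}$ and a larger $\rho$. The two functions under $\Gamma$ generate the same map. By Lemma \ref{lem:lift} they form the pair $\Lambda(G\star S)$. The inverse map is constructed in the same way: we apply $\Lambda$, then the inverse map of case (A) in each chart, and then $\Gamma$. Neither $\Lambda$ nor $\Gamma$ loses any domain. Hence both maps are near-identity.

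(c) We put
$$
  TF = \Gamma(TF^x,TF^y), \qquad
  T'\Xi = \nu^S, \quad\mbox{where }\; \nu=\langle\Xi\rangle,\; S=-\calB\Xi .
$$
Both maps equal the identity up to $O_2$. They do not reduce $\rho$; for $T'$ this is because $\nu$ does not depend on the angle.

If $F=\nu^S$, then $TF^x=\nu-\calD S^x$ and $TF^y=\nu-\calD S^y$. Applying $\Gamma$, we obtain $TF=\nu-\calD S$. In particular, $TT'=\id$.

Conversely, let $F$ be small. By case (A) we have $F^x=\nu^{S_1}$ and $F^y=\tilde\nu^{S_2}$ for some small $\nu,\tilde\nu,S_1,S_2$. The function obtained from $S_1$ by (\ref{L}) solves the Hamilton--Jacobi equation in the $y$-chart for $\frac15<|y|<1$, with the right-hand side $\nu$. By the uniqueness in (\ref{HJ}), $\tilde\nu=\nu$ and this function differs from $S_2$ by a function of $p$. So we may assume that $S_1$ and $S_2$ are compatible. Then $(S_1,S_2)=\Lambda S$ for some $S$, and $F=\nu^S$. The function $\nu^S$ does not depend on $\langle S\rangle$. Hence $T'TF=F$, and (c) follows. \qed

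\section{Germs}
\label{sec:germs}

\subsection{The modulus of a germ}

Scales exist for the following reason. Take an interval of length $\kappa_0/20$ centered at $\omega_0\pm\kappa_0$. The numbers in it which violate the Diophantine inequality with $\kappa=2\kappa_0$ have measure at most $\sum_{k\ge1}(k\kappa_0+3)\,4\gamma\kappa_0k^{-3}$. This is less than $\kappa_0/20$ for small $\gamma$.

Fix a scale. Below $o(1)$ refers to $\kappa\to0$. We put $I=\kappa(p-p_0)/b$, $p_0=(\omega_0-\omega)/\kappa$, and divide $H$ by $\kappa/b$. In case (E) we rescale $x$ and $y$ by $\sqrt{\kappa/b}$. Up to a constant we obtain
\begin{equation}
\label{scaled}
  H = \omega p + \kappa\big(p^2/2+F_0\big), \qquad F_0=O(\kappa^{1/2}).
\end{equation}
The estimate holds for $|p|<4$ in a fixed complex strip in $q,t$. In case (E) the strip in $q$ may be taken as wide as we wish.

We use Kolmogorov's theorem \cite{Kol} in the following form (see \cite{Pos} for the smallness condition and \cite{Mos} for complex perturbations).\footnote{The iteration uses neither the reality of $F_0$ nor any property of the numbers $(l+k\omega_\pm)/\kappa$ other than the lower bounds $\gamma k^{-2}$ for $k\ne0$ and $1$ for $k=0$, $l\ne0$.}
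\smallskip

{\it Let $F_0$ be a holomorphic, not necessarily real, function on such a domain. If $\sup|F_0|$ is less than a constant depending only on $\gamma$ and on the strips, then there exist a number $p_\pm$ and a function $\Sigma^\pm=\varphi_0(q,t)+(p-p_\pm)\varphi_1(q,t)$, holomorphic in a given smaller strip, such that
\begin{equation}
\label{kolm}
  \Sigma^\pm_t + H(q,p+\Sigma^\pm_q,t)
  = \mathrm{const} + \omega_\pm(p-p_\pm) + O\big((p-p_\pm)^2\big).
\end{equation}
The quantities $p_\pm\mp1$, $\varphi_0$, $\varphi_1$ tend to zero together with $F_0$.}
\smallskip

A small solution of (\ref{kolm}) is unique up to adding constants to $\varphi_0$ and $\varphi_1$. To see this, use one solution as a change of variables. After a shift of $p$ the Hamiltonian becomes $\omega_\pm p+\kappa K$, where $K=p^2(\frac12+o(1))$. For another solution $(p_*,\varphi_0,\varphi_1)$ put $u=p_*+\partial_q\varphi_0$ and $\calD_*=\kappa^{-1}(\partial_t+\omega_\pm\partial_q)$. Then
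$$
  \calD_*\varphi_0 = \mathrm{const}-K(q,u,t), \qquad
  \calD_*\varphi_1 = -(1+\partial_q\varphi_1)K_p(q,u,t).
$$
If the strips are reduced by $\delta$, these equations give $|\partial_q\varphi_0|\le C\delta^{-C}|u|^2$ and $|\partial_q\varphi_1|\le C\delta^{-C}|u|$. The mean value of the second equation then gives $|p_*|\le C\delta^{-C}|u|^2$. Iterating the resulting quadratic bound for $u$, we obtain $u=0$.

Now we straighten both tori at once. In case (A) we normalize $\Sigma^\pm$ to have zero mean. Let $G$ be the cubic polynomial in $p$ which has the same $1$-jets at $p_\pm$ as $\Sigma^\pm$. By (\ref{kolm}) both $G$ and $\calD G$ are $o(1)$.

In case (E) we solve (\ref{kolm}) in the variable $x$ on a very wide annulus. By (\ref{L}) we obtain compatible pairs for $p$ near $p_\pm$. We apply $\Gamma$ to them, subtract the mean values, and let $G$ be the cubic polynomial with the resulting $1$-jets. Lemma \ref{lem:lift} holds, with the same proof, on the disc $|J|<3$ if $d$ is replaced by $1$ in all the norms and compatibility is understood as (\ref{L}). Outside $|J|\le0.3$ the value of $\Lambda G$ at $p$ is a holomorphic function of $p$ and of the value of $G$ at $p$. Hence $\Lambda G$ has the required $1$-jets at $p_\pm$ in both charts.

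In both cases $p_\pm$ and $G$ are real by uniqueness. We take the image of $\Phi_G$ as the new variables and put $I_\pm=\kappa(p_\pm-p_0)/b$. An affine change of $p$, which is $o(1)$-close to the identity, moves $p_\pm$ to $\pm1$. It is accompanied by the corresponding rescaling of $H$ and of $x,y$. The Hamiltonian keeps the form (\ref{scaled}), with a perturbation $o(1)$ on a neighborhood of the closure of $D_{3\pi/4}$. This perturbation equals a constant plus $O((p\mp1)^2)$ near each of the points $p=\pm1$. Subtracting a constant and a multiple of $p-p^3/3$, we arrive at (\ref{H}) with $|c|+\|F\|_{Y^2}=o(1)$. So the modulus of the germ is defined for small $\kappa$.

\subsection{Proof of Theorem \ref{theo:germ}}

(i)$\Rightarrow$(ii). Let $\Psi$ be a conjugacy. In case (E) its linear part at $t=0$ commutes with the rotation through $2\pi\omega_0$. Since $2\omega_0\notin\mZ$, it is a rotation, and this rotation does not depend on $t$. In case (A) the restriction of $\Psi$ to $I=0$ is a rotation because $\omega_0$ is irrational. As $\Psi$ is symplectic, it has the form $(q+\vartheta+O(I),\,I+O(I^2))$.

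So in the scaled variables $\Psi$ is $o(1)$-close to a rotation on a fixed complex domain. Here we decrease $\tau$ and, in case (A), $\rho$ if necessary. Rotations commute with all our constructions. Therefore we may rotate the first germ and assume that $\Psi$ is $o(1)$-close to the identity.

The map $\Psi$ is exact. By the uniqueness in (\ref{kolm}) it takes the tori with the frequencies $\omega_\pm$ to one another. Hence the actions $I_\pm$ of the two germs are equal. In the straightened variables, and in each chart in case (E), $\Psi$ has a generating function $G$ such that $G_Q$ and $G_p$ are $o(1)$ and $G_Q=0$ at $p=\pm1$.

Adding to $G$ a function of $t$, we may assume that
$$
  H(q,p,t) = H'(Q,P,t)+G_t+\mathrm{const}.
$$
At $p=\pm1$ this equation shows that the periodic functions $G|_{p=\pm1}$ of $t$ have constant derivatives. So they are constant. The same two equations then show that $c=c'$ and that the constant in the last display vanishes.

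Subtracting from $G$ an affine function of $p$ amounts to one more small rotation. After that $G$ vanishes at $p=\pm1$, so $G$ and $G_Q$ are $o(1)$ in $Y^1$. By (\ref{conj}), $\calD G$ is $o(1)$ in $Y^2$. Thus $\Psi$ is a small transformation for small $\kappa$, and (ii) follows from Theorem \ref{theo:class}(2).
\smallskip

(ii)$\Rightarrow$(iii) is obvious.
\smallskip

(iii)$\Rightarrow$(i). By Theorem \ref{theo:class}(2) the straightened systems are conjugate by the composition of a rotation and a real small transformation. Since the numbers $I_\pm$ coincide, both germs were rescaled by the same factor. Hence we obtain a real-analytic symplectic conjugacy in the original variables, defined near the set $I=0$. It remains to check that it preserves this set.

In case (E) the origin is the only fixed point of the period map in a small neighborhood, so it is preserved. In case (A) the image of the circle $I=0$, $t=0$ is an invariant graph of a twist map, with the rotation number $\omega_0$. Disjoint invariant graphs cannot have the same irrational rotation number \cite[Section 13.2]{KH}. So this graph meets the circle $I=0$. The dynamics on both curves is minimal. Therefore they coincide. \qed

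\begin{thebibliography}{99}

\bibitem{Birk} G. D. Birkhoff, {\it Dynamical Systems}. AMS Colloq. Publ. 9, 1927.

\bibitem{CMS} C. Carminati, S. Marmi, D. Sauzin, There is only one KAM curve. Nonlinearity 27 (2014); arXiv:1104.2979.

\bibitem{Eca} J. Ecalle, {\it Les fonctions r\'esurgentes}, II. Publ. Math. d'Orsay, 1981.

\bibitem{Fay} B. Fayad, Lyapunov unstable elliptic equilibria. J. Amer. Math. Soc. 36 (2023).

\bibitem{FKT} C. Fierobe, V. Kaloshin, F. Trujillo, Rigidity of Mather's $\beta$-function on a KAM set for analytic billiards-like maps and unique quasianalytic continuation. arXiv:2608.15401.

\bibitem{GS} M. Garay, D. van Straten, The Hamiltonian normal form. arXiv:2605.20909.

\bibitem{GG} V. Gelfreich, N. Gelfreikh, Unique resonant normal forms for area preserving maps at an elliptic fixed point. Nonlinearity 22 (2009); arXiv:0809.1614.

\bibitem{KH} A. Katok, B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}. Cambridge Univ. Press, 1995.

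\bibitem{Kol} A. N. Kolmogorov, On conservation of conditionally periodic motions for a small change in Hamilton's function. Dokl. Akad. Nauk SSSR 98 (1954), 527--530.

\bibitem{Krik} R. Krikorian, On the divergence of Birkhoff normal forms. Publ. Math. IH\'ES 135 (2022), 1--181.

\bibitem{KP} S. Kuksin, J. P\"oschel, On the inclusion of analytic symplectic maps in analytic Hamiltonian flows and its applications. In: Seminar on Dynamical Systems, Birkh\"auser, 1994.

\bibitem{LS} R. de la Llave, M. Saprykina, Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation. arXiv:2103.13535.

\bibitem{Lor} F. Loray, A preparation theorem for codimension-one foliations. Ann. of Math. 163 (2006); arXiv:math/0402411.

\bibitem{MR} J. Martinet, J.-P. Ramis, Classification analytique des \'equations diff\'erentielles non lin\'eaires r\'esonnantes du premier ordre. Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 571--621.

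\bibitem{Mos} J. Moser, Convergent series expansions for quasi-periodic motions. Math. Ann. 169 (1967), 136--176.

\bibitem{PM} R. P\'erez-Marco, Convergence or generic divergence of the Birkhoff normal form. Ann. of Math. 157 (2003), 557--574.

\bibitem{Poi} H. Poincar\'e, {\it Les m\'ethodes nouvelles de la m\'ecanique c\'eleste}, I, Chapter V. Gauthier-Villars, 1892.

\bibitem{Pos} J. P\"oschel, A lecture on the classical KAM theorem. Proc. Sympos. Pure Math. 69 (2001), 707--732.

\bibitem{PT} A. Pronin, D. Treschev, On the inclusion of analytic maps into analytic flows. Regul. Chaotic Dyn. 2 (1997).

\bibitem{Sie} C. L. Siegel, \"Uber die Existenz einer Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung. Math. Ann. 128 (1954), 144--170.

\bibitem{TT} K. Takasaki, T. Takebe, Integrable hierarchies and dispersionless limit. Rev. Math. Phys. 7 (1995), 743--808.

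\bibitem{Tre} D. Treschev, Combinatorics of Hamiltonian normal forms. arXiv:2605.02839.

\bibitem{Vor} S. M. Voronin, Analytic classification of germs of conformal mappings $(\mC,0)\to(\mC,0)$ with identity linear part. Funct. Anal. Appl. 15 (1981), 1--13.

\end{thebibliography}

\end{document}
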